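\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\bH}{\mathbf H}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The sharp isodiametric inequality for $\sigma_1$]{The sharp isodiametric inequality for the first Steklov eigenvalue in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the problem of maximizing the first nonzero Steklov eigenvalue among planar domains of given diameter, without any assumption of convexity, symmetry or topology. There is exactly one maximizer up to rigid motions. It has two axes of symmetry and two corners, its eigenvalue is double, and its Riemann map is given by the solution of a convex problem. The resulting sharp inequality extends to nonpositively curved disks and, unlike Weinstock's inequality, is quantitatively stable. The proof rests on a new variational formula in which the orthogonality to constants is replaced by the vanishing at one interior point.
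\end{abstract}

\maketitle

\section{Introduction}

Bounding an eigenvalue by a geometric quantity, and finding the shapes for which the bound is attained, is one of the oldest themes of spectral geometry. For the Steklov problem, accounts of this theme can be found in the surveys \cite{GP,CGGS}.

Throughout the paper, a \emph{domain} is a bounded connected open set with Lipschitz boundary. The Steklov eigenvalues $0=\sigma_0(\Omega)<\sigma_1(\Omega)\le\sigma_2(\Omega)\le\dots$ of a domain $\Omega$ are the numbers $\sigma$ for which
\[
\Delta u=0\ \text{ in }\Omega,\qquad \p_nu=\sigma u\ \text{ on }\p\Omega
\]
has a nonzero solution. In particular,
\[
\sigma_1(\Omega)=\min_{u\in H^1(\Omega)}\frac{\int_\Omega|\nabla u|^2\,dx}{\min_{c\in\R}\int_{\p\Omega}(u-c)^2\,ds}.
\]
Writing $D(\Omega)$ for the diameter, we study the scale invariant problem
\begin{equation}\label{pb}
\max\{\sigma_1(\Omega)D(\Omega):\ \Omega\subset\R^2\text{ a domain}\}.
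\end{equation}

With the two other classical constraints, the answer is round. Weinstock \cite{We} showed that the disk maximizes $\sigma_1$ among simply connected planar domains of given perimeter, and Brock \cite{Br} that the ball does so at given volume. Weinstock's theorem was extended to convex sets of any dimension in \cite{BFNT}.

For the diameter, Bogosel, Bucur and Giacomini \cite{BBG} proved that $\sigma_kD$ is bounded, and Gu and Wan \cite{GW} recently found the optimal order in $k$. The search for maximizers was started by Al Sayed, Bogosel, Henrot and Nacry \cite{ABHN}. They proved existence in the convex class, discovered that the ball is not optimal, and obtained the multiplicity of the optimal eigenvalue under a regularity assumption. Their computations suggest that \eqref{pb} is solved by a symmetric shape with two corners. To our knowledge, the best upper bound available for \eqref{pb} was $\pi$, which follows from Weinstock's inequality.

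We identify the solution of \eqref{pb}. Let $\D$ be the unit disk, $\T$ its boundary and $P_a$ the Poisson kernel with pole $a$. Consider the maximization of a concave functional under linear constraints,
\begin{equation}\label{Lambda}
\Lambda=\max_w\int_{-1}^1\exp\Big(\int_\T P_t\log w\Big)dt,
\end{equation}
where $w\ge0$ is subject to $\int_\T u^2w\le\int_\D|\nabla u|^2$ for every harmonic $u$ with $u(0)=0$. We show that \eqref{Lambda} has a unique solution $w_*$, and that $w_*$ is the boundary modulus of the derivative of a conformal map onto a domain $\Omega_*$. Our main result (Theorem \ref{main}) is that
\[
\sigma_1(\Omega)D(\Omega)\le\Lambda\qquad\text{for every domain }\Omega\subset\R^2,
\]
with equality if and only if $\Omega$ is similar to $\Omega_*$. Moreover, the deficit controls the square of the distance to $\Omega_*$ (Theorem \ref{stab}). No such estimate holds for Weinstock's inequality, which is unstable \cite{BN}. We do not have a closed form for $\Lambda$, and we do not treat higher eigenvalues or higher dimensions.

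The obstacle to uniqueness is that $1/\sigma_1$ is not a convex function of the conformal boundary weight (see \cite{KM}). We show that $\sigma_1$ is the maximum, over the points $a$ of the disk, of the lowest Rayleigh quotient among harmonic functions vanishing at $a$. This splits \eqref{pb} into convex problems indexed by $a$. A second variation argument then shows that their value has no local minimum in $a$, which forces the best $a$ to lie on an axis of symmetry.

Conformal transplantation goes back to \cite{Sz,We}, and our formula for $\sigma_1$ takes the place of the centering argument of \cite{Sz,He}. It is an analogue of Fiedler's characteristic vertex of a tree \cite{Fi}. Optimality conditions in the form of a sum of squares of eigenfunctions, and the use of the Hopf differential, are familiar from \cite{Na,FS}. Summing a second variation over conformal directions is a device of Lawson and Simons \cite{LS}, and boundary multipliers are also used, for the Neumann problem, in \cite{OA}.

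Section \ref{sec2} contains the formula for $\sigma_1$, the existence of optimal weights and their optimality conditions. In Section \ref{sec3} we prove symmetry and uniqueness, construct $\Omega_*$, and establish the sharp inequality and its stability. Section \ref{sec4} compares the results with the known numerical simulations.

\section{Existence, optimality conditions}\label{sec2}

\subsection{Reduction to the disk}
Put $I=(-1,1)$. Integrals without a domain are taken over $\T$ with respect to arc length, so that $\int P_a=1$. A function $u$ on $\T$ is identified with its harmonic extension $u(a)=\int uP_a$. Its variance at $a$ is
\[
V_a(u)=\frac12\iint\big(u(s)-u(t)\big)^2P_a(s)P_a(t)=\int u^2P_a-u(a)^2 .
\]
Let $\cH=H^{1/2}(\T;\R)$. The Dirichlet integral is given by Douglas' formula
\begin{equation}\label{douglas}
E(u)=\int_\D|\nabla u|^2=2\pi\sum_n|n||\hat u(n)|^2=\frac1{2\pi}\iint\frac{|u(s)-u(t)|^2}{|s-t|^2}.
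\end{equation}
We denote by $\cN$ the Dirichlet-to-Neumann map, that is, the Fourier multiplier $|n|$.

We use the following classical facts on the Hardy spaces $\bH^p$, see \cite[Chapters 2 and 3]{Du}.
\begin{itemize}
\item A conformal map $f$ of $\D$ onto a rectifiable Jordan domain extends to a homeomorphism of the closures, and $f'\in\bH^1$.
\item If $0\not\equiv h\in\bH^1$, then $|h(a)|\le\exp\int P_a\log|h|$, and equality at one point holds if and only if $h$ is outer.
\item The quotient of an $\bH^1$ function by an outer function is in $\bH^1$ if its boundary values are integrable.
\item By the Fej\'er--Riesz inequality, $\int_Ih(t)^2dt\le\int h^2$ for real $h\in L^2(\T)$.
\end{itemize}

A \emph{weight} is a nonzero function $w\ge0$ in $L^1(\T)$. For $a\in\D$, let $\sigma_1(w)$ and $\lambda_a(w)$ be the largest nonnegative numbers such that, for all $u\in\cH$,
\[
\sigma_1(w)\inf_{c\in\R}\int(u-c)^2w\le E(u),\qquad \lambda_a(w)\int\big(u-u(a)\big)^2w\le E(u).
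\]
Clearly $\lambda_a(w)\le\sigma_1(w)$. If $\sigma_1(w)>0$, then $\cH\subset L^2(w)$, and the inclusion is continuous by the closed graph theorem. In that case $\lambda_a(w)>0$ for every $a$. We also set
\[
F_w(z)=\exp\int P_z\log w,\qquad \ell(w)=\int_IF_w(t)\,dt .
\]
By Jensen's inequality $F_w\le(\int P_z\sqrt w)^2$, so $\ell(w)\le\int w$.

For a conformal or anticonformal automorphism $m$ of $\D$, put $m^*w=(w\circ m)|m'|$. Then
\[
\sigma_1(m^*w)=\sigma_1(w),\qquad\lambda_a(m^*w)=\lambda_{m(a)}(w),
\]
and $\ell(m^*w)=\ell(w)$ whenever $m(I)=I$. This last case includes the reflections in the two axes and the maps
\[
m_x(z)=\frac{z+x}{1+xz},\qquad x\in I .
\]
The map $z=\tanh(\zeta/2)$, $\zeta=\xi+i\eta$, sends the strip $S=\{|\eta|<\pi/2\}$ onto $\D$ and turns the $m_x$ into horizontal translations.

\begin{lemma}\label{reduce}
Let $\Omega\subset\R^2$ be a domain and $\widehat\Omega$ the domain obtained by filling its holes. Let $f:\D\to\widehat\Omega$ be a conformal map with $|f(1)-f(-1)|=D(\Omega)$, and let $w=|f'|$ on $\T$. Then
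\[
\sigma_1(\Omega)\le\sigma_1(\widehat\Omega)=\sigma_1(w),\qquad D(\Omega)\le\int_I|f'|\,dt\le\ell(w).
\]
The first inequality is strict if $\Omega$ has a hole, and the last one is strict unless $f'$ is outer.
\end{lemma}

\begin{proof}
As in \cite{ABHN}, restrict to $\Omega$ a first eigenfunction of $\widehat\Omega$. The denominator of the Rayleigh quotient does not decrease, and the numerator decreases strictly if there is a hole. The identity $\sigma_1(\widehat\Omega)=\sigma_1(w)$ follows from the conformal invariance of the Dirichlet integral and the density of functions that are continuous up to the boundary. The rest follows from the facts recalled above.
\end{proof}

\subsection{A variational formula for the first eigenvalue}
Let $\cW_a$ be the convex set of weights with $\lambda_a(w)\ge1$. For $w\in\cW_a$, the form $Q(u)=E(u)-\int u^2w$ is nonnegative on $\{u\in\cH:u(a)=0\}$. Its null vectors form a linear space $N_a$, and each $u\in N_a$ satisfies
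\begin{equation}\label{EL}
\cN u=wu+\mu P_a\qquad\text{for some }\mu\in\R .
\end{equation}

\begin{lemma}\label{null}
The map $u\mapsto\nabla u(a)$ is injective on $N_a$. In particular $\dim N_a\le2$.
\end{lemma}

\begin{proof}
We may assume $a=0$. Let $u\in N_0$ with $\nabla u(0)=0$, so that $\hat u(0)=\hat u(\pm1)=0$. Put $v=zu$ on $\T$. Then $\hat v(0)=0$ and $|v|=|u|$. Since $|\hat u(n)|=|\hat u(-n)|$, we also have $E(v)=E(u)$. Hence $\re v$ and $\im v$ belong to $N_0$. By \eqref{EL}, $\cN v-z\cN u$ is a linear combination of $1$ and $z$. But
\[
\cN v-z\cN u=\sum_{n\ge0}\hat u(n)z^{n+1}-\sum_{n<0}\hat u(n)z^{n+1}.
\]
Thus $\hat u(n)=0$ for $n\ne0,-1$, and $u=0$.
\end{proof}

\begin{theorem}\label{pin}
For every weight $w$, the function $a\mapsto\lambda_a(w)$ is continuous and
\[
\sigma_1(w)=\max_{a\in\D}\lambda_a(w).
\]
\end{theorem}

\begin{proof}
We may assume $\sigma_1(w)>0$. The function
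\[
a\mapsto\lambda_a^{-1/2}=\sup_{E(u)\le1}\|u-u(a)\|_{L^2(w)}
\]
is locally Lipschitz. For $b\ne0$ put
\begin{equation}\label{G}
G_b(z)=\frac{\log|1-\bar bz|}{\log(1-|b|^2)},\qquad\text{so that}\quad E(G_b)=\frac{\pi}{|\log(1-|b|^2)|}.
\end{equation}
We have $G_b(0)=0$ and $G_b(b)=1$. As $|b|\to1$, $G_b$ tends to $0$ in $\cH$, hence in $L^2(w)$, and therefore $\lambda_b\to0$. So $\lambda_a$ attains its maximum. After an automorphism and a scaling, the maximum is $\lambda_0=1$.

Suppose that $\sigma_1(w)>1$, and put $M=\int w$. The form $Q$ is coercive on $\cH'=\{v\in\cH:\int vw=0\}$. This space is $Q$-orthogonal to the constants, and $Q(1)=-M$. Let $h_a\in\cH'$ satisfy $Q(h_a,v)=v(a)$ for all $v\in\cH'$, and put $g_a=h_a-1/M$. Then $Q(g_a,u)=u(a)$ for all $u\in\cH$. The function
\[
\gamma(a)=g_a(a)=Q(g_a)=Q(h_a)-1/M
\]
is smooth. Since $g_a(b)=g_b(a)$, we have $\nabla\gamma(a)=2(\nabla g_a)(a)$.

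Let $u=c+v$ with $v\in\cH'$ and $u(a)=0$. Then $c=-Q(h_a,v)$, so
\[
Q(u)=Q(v)-Mc^2\ge\big(1-MQ(h_a)\big)Q(v)=-M\gamma(a)Q(v).
\]
If $\gamma(a)<0$, this gives $\lambda_a>1$. Hence $\gamma\ge0$ in $\D$. If $\gamma(0)>0$, then $u=1-g_0/\gamma(0)$ vanishes at $0$ and $Q(u)=-M-1/\gamma(0)<0$, which contradicts $\lambda_0=1$.

Therefore $\gamma$ has the minimum $\gamma(0)=0$. It follows that $g_0\in N_0$ and $\nabla g_0(0)=0$. By Lemma \ref{null} we get $g_0=0$, which is absurd.
\end{proof}

Testing with the real and imaginary parts of an automorphism that vanishes at $a$ gives
\begin{equation}\label{mass}
\int w\le2\pi\qquad\text{for all }w\in\cW_a .
\end{equation}
Together with Theorem \ref{pin}, this is Weinstock's inequality.

\subsection{Existence}
We now fix $a\in\D$ and consider the convex problem
\begin{equation}\label{Phi}
\Phi(a)=\sup_{w\in\cW_a}\ell(w)=\sup_w\lambda_a(w)\ell(w).
\end{equation}
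Note that $0<\Phi\le2\pi$ and that $\Phi(0)$ is the number $\Lambda$ of \eqref{Lambda}. The function $\Phi$ is lower semicontinuous, as a supremum of continuous functions. It is invariant under the maps $m_x$ and under conjugation.

\begin{proposition}\label{exist}
The supremum in \eqref{Phi} is attained in $\cW_a$.
\end{proposition}

\begin{proof}
Let $J_\delta$ be the set of points of $\T$ at distance less than $\delta$ from $\pm1$. Testing with the functions $G_{\pm(1-\delta)}$ of \eqref{G} gives $\int_{J_\delta}w\le C/|\log\delta|$ for small $\delta$, uniformly in $w\in\cW_a$. Write $\sqrt w=h_1+h_2$ with $h_1=\sqrt w\,\mathbf 1_{J_\delta}$. On $I$ we have
\[
F_w\le2h_1^2+2h_2^2,\qquad\int_Ih_1^2\le\frac C{|\log\delta|},\qquad h_2\le C_\delta,
\]
by the Fej\'er--Riesz inequality and \eqref{mass}. So the functions $F_w$, $w\in\cW_a$, are uniformly integrable on $I$.

Take a maximizing sequence $w_n$ such that $\sqrt{w_n}$ converges weakly in $L^2(\T)$, and call the limit $\sqrt w$. On nonnegative functions, $h\mapsto\int u^2h^2$ is convex and lower semicontinuous, while $h\mapsto\int P_t\log h$ is concave and upper semicontinuous. Hence $w$ satisfies the constraints and $\limsup F_{w_n}\le F_w$ pointwise. By uniform integrability, $\ell(w)\ge\Phi(a)$.
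\end{proof}

\subsection{Optimality conditions}
Let $w$ be a maximizer in \eqref{Phi}. Since $\ell(w)>0$, $\log w$ is integrable. Put
\[
K=\int_IF_w(t)P_t\,dt .
\]
This function on $\T$ is bounded below by a positive constant, is smooth on $\T\setminus\{\pm1\}$, and has integral $\Phi(a)$.

\begin{proposition}\label{opt}
There is a pair $U=(u_1,u_2)$ of elements of $N_a$ such that $\rho=|U|^2$ satisfies $\rho w=K$ on $\T$. Any such pair has the following properties.
\begin{enumerate}
\item[(a)] $E(U)=\Phi(a)$, and for every weight $w'$,
\begin{equation}\label{cert}
\ell(w')+\int_IF_w(t)\,V_t\big(\sqrt{w'/w}\big)\,dt\le\int\rho w' .
\end{equation}
\item[(b)] On $\T\setminus\{\pm1\}$, the functions $U$ and $w$ are smooth, and $\rho$ and $w$ are positive.
\item[(c)] $\liminf|U(t)|^2\ge1/\pi$ as $t\to\pm1$ in $I$.
\item[(d)] The differential $dU(a)$ is invertible.
\end{enumerate}
\end{proposition}

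\begin{proof}
Let $g\in L^\infty(\T)$ be such that $wg$ is bounded, and put $w_s=w(1+sg)$ for small $s>0$. Then $\ell(w_s)=\Phi(a)+s\int Kg+O(s^2)$. Since $\lambda_a(w_s)\ell(w_s)\le\Phi(a)$, there is $v_s\in\cH$ with $v_s(a)=0$, $E(v_s)=1$ and
\[
\int v_s^2w(1+sg)\ge1+\frac s{\Phi(a)}\int Kg-O(s^2).
\]
As $\int v_s^2w\le1$, we deduce that $Q(v_s)=O(s)$ and $\int v_s^2wg\ge\Phi(a)^{-1}\int Kg-O(s)$. A weak limit $v$ of $v_s$ belongs to $N_a$ and satisfies $E(v)\le1$. Because $\cH$ embeds compactly in $L^2(\T)$, it also satisfies $\int v^2wg\ge\Phi(a)^{-1}\int Kg$.

By Lemma \ref{null}, the convex hull $\mathcal C$ of $\{v^2w:v\in N_a,\ E(v)\le1\}$ is compact in $L^1(\T)$. We have shown that $\Phi(a)^{-1}\int Kg\le\max_{h\in\mathcal C}\int hg$. Replacing $g$ by $g\mathbf 1_{\{w\le n\}}$ and letting $n\to\infty$, we get the same for every $g\in L^\infty(\T)$. By the Hahn--Banach theorem, $K/\Phi(a)\in\mathcal C$. Since $\dim N_a\le2$, diagonalizing a quadratic form gives $K=(u_1^2+u_2^2)w$.

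(a) We have $E(U)=\int\rho w=\int K=\Phi(a)$. With $q=w'/w$,
\[
\int\rho w'=\int_IF_w(t)\Big(\int qP_t\Big)dt,\qquad
\ell(w')\le\int_IF_w(t)\Big(\int\sqrt q\,P_t\Big)^2dt,
\]
the second by Jensen's inequality. This is \eqref{cert}.

(b) The function $|wU|^2=Kw$ is locally integrable on $\T\setminus\{\pm1\}$. By \eqref{EL} and the ellipticity of $\cN$, $U$ is locally in $H^1$ there, hence H\"older continuous of exponent $1/2$. At a zero of $U$, the function $w=K/|U|^2$ would not be integrable. So $U$ does not vanish, and \eqref{EL} with $w=K/|U|^2$ gives smoothness by iteration.

(c) Apply \eqref{cert} to $w'=P_t$. Since $\ell(P_t)=\ell(P_0)=1/\pi$, we get
\[
|U(t)|^2+V_t(u_1)+V_t(u_2)\ge1/\pi .
\]
Moreover $V_t(u)\to0$ as $t\to\pm1$ for every $u\in\cH$. Indeed, this holds for continuous $u$, and $V_t(u)\le E(u)/2\pi$.

(d) By Lemma \ref{null}, it is enough to show that $u_1$ and $u_2$ are linearly independent. Otherwise $\rho=u^2$ with $u\in N_a$. By (b), $u$ has a constant sign on each open semicircle with endpoints $\pm1$. The two signs are opposite because $u(a)=0$. Each semicircle has harmonic measure $1/2$ at $t\in I$, so $u(t)^2\le2V_t(u)\to0$. This contradicts (c).
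\end{proof}

\section{Qualitative properties}\label{sec3}

\subsection{Symmetry and uniqueness}
It remains to find the best point $a$. We do so by changing the phase of $U$, which moves its zero and leaves $\rho$ unchanged.

\begin{lemma}\label{saddle}
Let $a$, $w$, $U$ be as in Proposition \ref{opt}. There is a smooth function $e$ near $a$, with $e(a)=\Phi(a)$, such that
\begin{equation}\label{upper}
\int\rho w'\le e(b)\qquad\text{for all $b$ near $a$ and all }w'\in\cW_b .
\end{equation}
If $a$ is a critical point of $e$, then the Hessian of $e$ at $a$ is indefinite.
\end{lemma}

\begin{proof}
Regard $U$ as complex valued. To construct $e$, we use an automorphism to move $a$ to $0$. For $c\in\mathbb C$ put, on $\T$,
\[
\phi_c(z)=\re(\bar cz),\qquad U_c=e^{i\phi_c}U .
\]
Then $U_c$ depends smoothly on $c$ in $H^{1/2}$, and $|U_c|^2=\rho$. At $c=0$, the differential of $c\mapsto U_c(0)$ is
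\[
c\mapsto\tfrac i2\big(\widehat U(1)c+\widehat U(-1)\bar c\big)=\tfrac i2\,dU(0)c ,
\]
which is invertible. By the implicit function theorem there is a local diffeomorphism $b\mapsto c(b)$, with $c(0)=0$, such that $U_{c(b)}(b)=0$. Put $e(b)=E(U_{c(b)})$. Testing $w'\in\cW_b$ with the two components of $U_{c(b)}$ gives \eqref{upper}.

By \eqref{douglas}, the second order term in the expansion of $E(U_c)$ at $c=0$ is
\[
E(\phi_cU)-E(U,\phi_c^2U)=\frac1{2\pi}\iint U(s)\cdot U(t)\,\frac{(\phi_c(s)-\phi_c(t))^2}{|s-t|^2}.
\]
The sum of these expressions for $c=1$ and $c=i$ is $\frac1{2\pi}|\int U|^2=0$. So the Hessian of $c\mapsto E(U_c)$ at $0$ has zero trace. At a critical point, the Hessian of $e$ is congruent to it, hence is either indefinite or zero.

To exclude the second case, return to the original coordinates. The weight $w_x=m_{-x}^*w$ belongs to $\cW_{m_x(a)}$, and $\ell(w_x)=\Phi(a)$. By \eqref{cert} and \eqref{upper},
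\[
e(m_x(a))-e(a)\ge\int_IF_w(t)\,V_t\big(\sqrt{w_x/w}\big)\,dt .
\]
By Proposition \ref{opt}(b), $x^{-1}(\sqrt{w_x/w}-1)$ has a pointwise limit $\beta$ on $\T\setminus\{\pm1\}$ as $x\to0$. If the left-hand side were $o(x^2)$, Fatou's lemma would give $V_t(\beta)=0$, so $\beta$ would be constant. But in the strip $S$, $-\beta$ is the logarithmic derivative of the transplanted weight along each boundary line. That weight would then be an exponential function, which is not integrable.
\end{proof}

\begin{theorem}\label{weights}
The function $y\mapsto\Phi(iy)$ is strictly decreasing on $[0,1)$. The problem \eqref{Lambda} has a unique solution $w_*$, which is symmetric with respect to both axes and satisfies $\sigma_1(w_*)=1$. Every weight satisfies
\[
\sigma_1(w)\,\ell(w)\le\Lambda,
\]
with equality only for the multiples of the weights $m_x^*w_*$.
\end{theorem}

\begin{proof}
By \eqref{cert} and \eqref{upper}, we have $e\ge\Phi$ near $a$, with equality at $a$. A local minimum of $\Phi$, strict or not, would therefore be a local minimum of $e$, which Lemma \ref{saddle} excludes. Since $\Phi$ is invariant under the $m_x$, the even function $\varphi(y)=\Phi(iy)$ has no local minimum on $(-1,1)$.

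Suppose that $0\le y_1<y_2$ and $\varphi(y_1)\le\varphi(y_2)$. By lower semicontinuity, $\varphi$ would attain its minimum over $[-y_2,y_2]$ at an interior point. This proves the first claim. In particular $\Phi\le\Lambda$, with equality exactly on $I$.

Let $w_*$ be a maximizer for $a=0$, with associated $U$ and $\rho$. If $w'\in\cW_0$ is another one, then $\int\rho w'\le E(U)=\ell(w')$. By \eqref{cert}, $w'/w_*$ is constant, and hence $w'=w_*$. Uniqueness implies the symmetries.

Finally, by Theorem \ref{pin}, every weight has a point $a$ such that
\[
\sigma_1(w)\ell(w)=\lambda_a(w)\ell(w)\le\Phi(a)\le\Lambda .
\]
Equality forces $a\in I$, and then $\sigma_1(w)\,m_a^*w=w_*$. Taking $w=w_*$ in the inequality gives $\sigma_1(w_*)\le1$, while $\sigma_1(w_*)\ge\lambda_0(w_*)\ge1$.
\end{proof}

From now on, $a=0$ and $w=w_*$. By Lemma \ref{null} and Proposition \ref{opt}(d), the map $u\mapsto\nabla u(0)$ is an isomorphism of $N_0$ onto $\R^2$, and it commutes with the two reflections. So $N_0$ has a basis $v_1,v_2$ with the parities of the coordinates $\re z$, $\im z$. The function $\rho=K/w_*$ is symmetric, so the term $v_1v_2$ can be dropped from its expression in this basis. Thus we may take $u_j$ to be a multiple of $v_j$. As $U$ is odd under $z\mapsto-z$, the multiplier $\mu$ in \eqref{EL} vanishes:
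\begin{equation}\label{stek}
\cN U=w_*U .
\end{equation}

\subsection{The optimal domain}
Let $f_*$ be the holomorphic function on $\D$ such that $f_*(0)=0$ and $f_*'$ is the outer function with modulus $w_*$ on $\T$ and $f_*'(0)>0$. It is continuous on $\overline\D$ and commutes with the two reflections. Moreover $f_*'=F_{w_*}$ on $I$, so $f_*(\pm1)=\pm\Lambda/2$. We have to prove that $f_*$ is injective and that its image has no cusp.

\begin{theorem}\label{shape}
The map $f_*$ is a conformal map onto a Lipschitz Jordan domain $\Omega_*$, symmetric with respect to both axes. The boundary of $\Omega_*$ is $C^\infty$ except at the points $\pm\Lambda/2$, where it has corners of opening $2\alpha\in(0,\pi)$. The function $\rho$ lies between two positive constants.
\end{theorem}

\begin{proof}
We work in the strip, and put $g(\zeta)=f_*(\tanh(\zeta/2))$. We regard $U$ as a harmonic function on $S$, and $\rho$ as a function of $\xi$ on the upper line $\eta=\pi/2$. On that line write
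\[
g'=We^{-i\vartheta},\qquad W>0,\quad\vartheta(0)=0,\qquad s(\xi)=\int_0^\xi W .
\]
Then $W$ is even, $\vartheta$ is odd, and $L=s(+\infty)\le\pi/2$ by \eqref{mass}. On the upper line, the relations \eqref{stek} and $\rho w_*=K$ become
\begin{equation}\label{strip}
U_\eta=WU,\qquad\rho W=k,\qquad\text{where}\quad k(\xi)=\frac1{2\pi}\int_\R\frac{g'(t)}{\cosh(\xi-t)}\,dt .
\end{equation}
The function $k$ is bounded and integrable, and $|k'|\le k$.

\smallskip
{\bf Step 1.} \emph{Estimates at infinity.} On the upper line, $\int_\R|U_\eta|^2=\int_\R kW<\infty$. Also $\nabla U\in L^2(S)$. Apply the local estimate for the Neumann problem around each rectangle $[n,n+1]\times[0,\pi/2]$. It shows that $U_\xi\in L^2$ on the upper line, and that the oscillation of $U$ on these rectangles tends to $0$ as $|n|\to\infty$. By Proposition \ref{opt}(b) and (c), we get $\inf\rho>0$. Consequently
\[
(\log W)'=b+r,\qquad b=k'/k,\quad|b|\le1,\qquad r=-\rho'/\rho\in L^2(\R).
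\]

Put $\psi=g''/g'$. Since $f_*'$ is outer, $\log|g'|$ is the Poisson integral in $S$ of $\log W$, placed on both lines. So $\re\psi$ is the Poisson integral of $b+r$, and $\psi$ is real on $\R$. Split $\psi=\psi_b+\psi_r$ accordingly, and let $d=\pi/2-|\eta|$. The interior gradient estimate and Plancherel's theorem give
\begin{equation}\label{psi}
|\re\psi_b|\le1,\qquad|\psi_b|\le C(1+|\log d|),\qquad\psi_r\in L^2(S),\qquad|\psi_r|\le Cd^{-1/2}.
\end{equation}

\smallskip
{\bf Step 2.} \emph{The curvature of the boundary.} On $S_+=\{0<\eta<\pi/2\}$ consider the holomorphic functions
\[
\kappa(\zeta)=\frac i{2\pi}\int_\R\frac{g'(t)}{\sinh(\zeta-t)}\,dt,\qquad
T=\sum_{j=1}^2(\p_\xi u_j-i\p_\eta u_j)^2,\qquad Z=T+i(\kappa'-\kappa\psi).
\]
They extend smoothly to both sides of $S_+$. We have $\kappa=k$ on the upper line, and $\re\kappa=g'/2$ on $\R$ by Plemelj's formula.

On $\R$, the function $T$ is real by the parities of $u_1$ and $u_2$, and $\re(\kappa'-\kappa\psi)=0$. On the upper line, \eqref{strip} gives $\im T=-W\rho'$ and $\re(\kappa'-\kappa\psi)=k'-kW'/W=W\rho'$. So $Z$ is real on both sides of $S_+$.

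Next, $Z\in L^1(S_+)$. This is clear for $T$. It holds for $\kappa$ and $\kappa'$, because $1/\sinh\in L^1(S_+)$ and $|g''|\le Cg'$ on $\R$. It holds for $\kappa\psi$ by \eqref{psi}, because $\psi$ is bounded for $\eta\le\pi/4$ and $|\kappa|\le Ck(\xi)$ for $\eta\ge\pi/4$.

By reflection, $Z$ extends to an entire function of period $i\pi$. By the mean value property it tends to $0$ as $|\xi|\to\infty$. Hence $Z=0$. Its real part on the upper line gives
\begin{equation}\label{curv}
\frac{\vartheta'}W=\frac{|U_\xi|^2}{\rho W^2}-1\ge-1 .
\end{equation}

\smallskip
{\bf Step 3.} \emph{Injectivity.} By \eqref{curv}, $\vartheta+s$ is nondecreasing. So $\vartheta$ has a limit $\alpha$ at $+\infty$, possibly infinite. The Cauchy--Riemann equations give
\begin{equation}\label{arg}
\arg g'(\xi+i\eta)=\int_0^\eta\re\psi(\xi+it)\,dt .
\end{equation}
Take $\eta=\pi/2$ and average over $\xi\in[n,n+1]$. By \eqref{psi} we obtain $|\alpha|\le\pi/2$. For $\xi>0$ it follows that
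\begin{equation}\label{angles}
-\frac\pi2<-s(\xi)\le\vartheta(\xi)\le\alpha+L-s(\xi)<\pi .
\end{equation}
For $0\le\xi_1<\xi_2$ these bounds give $\vartheta(\xi_2)-\vartheta(\xi_1)<\pi$, while $\vartheta(\xi_1)-\vartheta(\xi_2)\le s(\xi_2)-s(\xi_1)<\pi$. So the oscillation of $\vartheta$ on $[\xi_1,\xi_2]$ is less than $\pi$, and $\int_{\xi_1}^{\xi_2}We^{-i\vartheta}\ne0$. Thus the arc $\Gamma=\{g(\xi+i\pi/2):\xi>0\}$ is simple.

The function $\im f_*$ is harmonic in the upper half-disk and vanishes on $[-1,1]$. If it were nonpositive somewhere on the open upper semicircle, it would attain its minimum there. Hopf's lemma would give $g'<0$ at that point, which is impossible since $|\vartheta|<\pi$.

Similarly, $\re f_*$ is harmonic in the right half-disk, vanishes on $[-i,i]$ and is positive at $1$. If it were nonpositive at a point of $\Gamma$, Hopf's lemma would give a point of $\Gamma$ where $g'=iW$. This contradicts \eqref{angles}.

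So $\Gamma$ lies in the open first quadrant, and it joins a point of the positive imaginary axis to $\Lambda/2$. By symmetry, $f_*$ is injective on $\T$. By the argument principle, it maps $\D$ conformally onto a Jordan domain $\Omega_*$.

\smallskip
{\bf Step 4.} \emph{The corners.} The height of $\Gamma$ at the parameter $\xi$ is $\int_\xi^\infty W\sin\vartheta>0$. Hence $\alpha\ge0$.

Suppose that $\alpha=0$. Then $\vartheta\le L-s$ by \eqref{angles}. So, near $\Lambda/2$, the domain $\Omega_*$ has the form $\{|y|<Y(X)\}$, where $X=\Lambda/2-x$ and $Y(X)\le(1+o(1))X^2/2$. Let $v=(\ep-X)_+$ in this cusp and $v=0$ elsewhere. As $\ep\to0$,
\[
\int_{\Omega_*}|\nabla v|^2\le(1+o(1))\frac{\ep^3}3,\qquad\int_{\p\Omega_*}v^2\ge\frac{2\ep^3}3 .
\]
The odd function $v(f_*(z))-v(f_*(-z))$ then contradicts $\lambda_0(w_*)\ge1$. Hence $0<\alpha\le\pi/2$, and $\Omega_*$ is Lipschitz. By \eqref{stek}, the functions $u_j\circ f_*^{-1}$ are Steklov eigenfunctions of $\Omega_*$. They are therefore bounded, and so is $\rho$.

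By \eqref{psi} and \eqref{arg}, $\arg g'$ is a bounded harmonic function on $S$. Its limits at $+\infty$ are $-\alpha$ on the upper line and $\alpha$ on the lower one. It follows that
\begin{equation}\label{decay}
\psi(\xi)\to-2\alpha/\pi\qquad\text{as }\xi\to+\infty\text{ on }\R .
\end{equation}
Now $\log W\ge\log k-C$ and $\log k$ is Lipschitz, so the Poisson formula gives $g'\ge ck$ on $\R$ for some $c>0$. By \eqref{strip}, \eqref{decay} and Fatou's lemma,
\[
\int_\R\frac{e^{2\alpha t/\pi}}{\cosh t}\,dt\le\liminf_{\xi\to+\infty}\int_\R\frac{g'(\xi-t)}{g'(\xi)\cosh t}\,dt\le\frac{2\pi}c .
\]
Hence $\alpha<\pi/2$.
\end{proof}

\subsection{The sharp inequality and the multiplicity}
We can now solve problem \eqref{pb}.

\begin{theorem}\label{main}
Every domain $\Omega\subset\R^2$ satisfies
\[
\sigma_1(\Omega)D(\Omega)\le\Lambda,
\]
with equality if and only if $\Omega$ is similar to $\Omega_*$. Moreover:
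\begin{enumerate}
\item[(a)] $\sigma_1(\Omega_*)=\sigma_2(\Omega_*)=1<\sigma_3(\Omega_*)$;
\item[(b)] $D(\Omega_*)=\Lambda>2$, and the diameter is attained only between the two corners.
\end{enumerate}
\end{theorem}

\begin{proof}
The inequality follows from Lemma \ref{reduce} and Theorem \ref{weights}. We have $\sigma_1(\Omega_*)=\sigma_1(w_*)=1$ and $D(\Omega_*)\ge f_*(1)-f_*(-1)=\Lambda$. So equality holds for $\Omega_*$.

Conversely, suppose that $\sigma_1(\Omega)=1$ and $D(\Omega)=\Lambda$, and let $f$ and $w$ be as in Lemma \ref{reduce}. Then $\Omega$ has no hole, $f'$ is outer, and $w=m_x^*w_*$ for some $x$. So $f$ is equal to $f_*\circ m_x$ followed by a rigid motion. In particular $f(\pm1)$ are the corners, whichever diameter was chosen. Since $\Omega_*$ is not a disk, $\Lambda>2$.

By \eqref{stek}, the two-dimensional space $N_0$ consists of eigenfunctions for the eigenvalue $1$. If $u$ is any such eigenfunction, then $\int uw_*=0$, and so
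\[
0\le Q\big(u-u(0)\big)=-u(0)^2\int w_* .
\]
Hence $u(0)=0$ and $u\in N_0$. This proves (a).
\end{proof}

Since $\ell$ bounds the length of a curve, the same constant works for intrinsic distances.

\begin{corollary}
Let $M$ be either a simply connected planar domain, or a smooth compact Riemannian disk of nonpositive curvature. Then $\sigma_1(M)$ times the intrinsic diameter of $M$ is at most $\Lambda$.
\end{corollary}

\begin{proof}
In both cases $M$ is isometric to $\D$ with a metric $\chi^2|dz|^2$ such that $\chi\le F_w$, where $w$ is the boundary value of $\chi$. In the curved case this holds because $\log\chi$ is subharmonic. Given two interior points, we can choose the isometry so that they lie on $I$. Their distance is then at most $\ell(w)$, and Theorem \ref{weights} applies.
\end{proof}

\subsection{Stability}

\begin{theorem}\label{stab}
There is a constant $C$ with the following property. Let $\Omega\subset\R^2$ be a simply connected domain, scaled so that $\sigma_1(\Omega)=1$. Then, after a rigid motion, $\Omega$ has a Riemann map $f$ such that $f(0)=0$ and
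\[
\int_\T|f'-f_*'|\le C\sqrt{\Lambda-D(\Omega)} .
\]
In particular, the Hausdorff distance between $\p\Omega$ and $\p\Omega_*$, and the difference of their lengths, are at most a constant times $\sqrt{\Lambda-D(\Omega)}$.
\end{theorem}

\begin{proof}
Put $\ep=\Lambda-D(\Omega)$. By \eqref{mass} we may assume that $\ep$ is small. Let $f$ and $w$ be as in Lemma \ref{reduce}, and rotate $\Omega$ so that $f(1)-f(-1)=D(\Omega)$. By Theorem \ref{pin}, $w\in\cW_b$ for some $b$, and $\Phi(b)\ge\Lambda-\ep$. By the monotonicity in Theorem \ref{weights}, the orbit of $b$ under the maps $m_x$ passes as close to $0$ as we wish when $\ep$ is small.

Consider the function $e$ of Lemma \ref{saddle} for $a=0$. Since $U$ is odd, $E(U_{-c})=E(U_c)$, so $0$ is a critical point of $e$. The Hessian is indefinite. Hence $e\le\Lambda$ on a short segment centered at $0$ and transversal to $I$. This segment meets the orbit of $b$. Replacing $f$ by some $f\circ m_x$, we may assume that $b$ lies on it. Then \eqref{upper} gives $\int\rho w\le\Lambda$. We also translate $\Omega$ so that $f(0)=0$.

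Let $q=f'/f_*'$. Since $|q|=\rho w/K$ is integrable on $\T$, we have $q\in\bH^1$. Therefore
\[
\int K|q|=\int\rho w\le\Lambda,\qquad\int Kq=\int_If_*'q\,dt=D(\Omega)=\Lambda-\ep .
\]
The identity $|q-|q||^2=2|q|(|q|-\re q)$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{phase}
\int K\big|q-|q|\big|\le\sqrt{2\Lambda\ep}.
\end{equation}

Next, let $h=\sqrt{|q|}$ on $\T$. By \eqref{cert}, $\int_If_*'(t)V_t(h)\,dt\le\ep$. Put $v(\xi)=h(t)-h(0)$, where $t=\tanh(\xi/2)$ and $h(t)$ is the harmonic extension. Since $|\p_\xi P_t|\le P_t$, we have $v'(\xi)^2\le V_t(h)$. By \eqref{decay}, $\int_\xi^\infty g'\le Cg'(\xi)$ for $\xi\ge0$, and $g'$ is even. An integration by parts then gives Hardy's inequality $\int_\R v^2g'\le C\int_\R v'^2g'$. Hence
\[
\int K\big(h-h(0)\big)^2=\int_If_*'(t)V_t(h)\,dt+\int_\R v^2g'\,d\xi\le C\ep .
\]
Since $\int K=\Lambda$ and $\Lambda-\ep\le\int Kh^2\le\Lambda$, we get $|h(0)-1|\le C\sqrt\ep$. It follows that $\int K|h^2-1|\le C\sqrt\ep$. Together with \eqref{phase}, this yields $\int K|q-1|\le C\sqrt\ep$. Finally, $K|q-1|=\rho|f'-f_*'|$, and $\rho$ is bounded below.
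\end{proof}

\section{Comparison with numerical simulations}\label{sec4}

The shape computed in \cite[Section 4]{ABHN} for $k=1$ has a multiple eigenvalue, and its diameter appears to be attained only between two corners. Theorems \ref{shape} and \ref{main} prove these observations for problem \eqref{pb}, and show that there is no other maximizer. Equation \eqref{curv} says that the curvature of $\p\Omega_*$ is $|\p_\tau U|^2/|U|^2-1$, where $\p_\tau$ is the derivative with respect to arc length. This is the optimality condition of \cite{ABHN}, written for a double eigenvalue.

The value reported in \cite{ABHN} is $2.13623$, and it is $2.13536$ under a convexity constraint. This suggests that $\Lambda\approx2.136$ and that $\Omega_*$ is not quite convex. Neither statement is proved here. Uniqueness and symmetry of the maximizers of $\sigma_kD$ for $k\ge2$ also remain open.

\end{document}
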